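\documentclass[12pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Lval}{\mathcal{L}_{\mathrm{val}}}
\DeclareMathOperator{\RV}{RV}
\DeclareMathOperator{\rv}{rv}

\title[Model completeness and Tarski's problem]{Derivations, model completeness and Tarski's problem for $p$-adic exponentiation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
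We prove that the ring of $p$-adic integers with its exponential function is model complete, which is the $p$-adic counterpart of Wilkie's theorem. We also give an algorithm which decides whether a sentence about $p$-adic exponentiation holds for all but finitely many primes. No form of Schanuel's conjecture is assumed. The same method shows that $\CC((t))$ and $\RR((t))$ with exponentiation are decidable, as is the germ at the origin of the real exponential. All of these results come from an Ax--Kochen--Ershov principle with explicit axioms, which we prove by constructing derivations that respect exponentiation and applying a lemma of Ax.
\end{abstract}

\maketitle

\section{Introduction}

Tarski asked whether his decision procedure for the real field can be extended to the exponential function. The two main results on this question are Wilkie's theorem that the real exponential field is model complete \cite{Wil}, and the theorem of Macintyre and Wilkie that it is decidable if Schanuel's conjecture holds \cite{MW}. The field $\QQ_p$ is also model complete and decidable, so the same two questions arise for $p$-adic exponentiation.

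Put $q=p$ for odd $p$ and $q=4$ for $p=2$. The exponential series converges on $q\ZZ_p$, and we write $\QQ_{p,\exp}$ for the valued field $\QQ_p$ with this function. The strongest results we know of are due to Mariaule \cite{Mar1,Mar2}, who built on unpublished work of Macintyre. He proved model completeness after adding infinitely many further functions to the language, namely the coordinates of the exponential on finite extensions of $\QQ_p$. He also proved decidability under the $p$-adic Schanuel conjecture. To our knowledge, model completeness for the exponential alone has remained open. Our first result settles this.

\begin{thm}[Model completeness]\label{thm:mc}
For every prime $p$, the theories of $\QQ_{p,\exp}$ and of the exponential ring $(\ZZ_p,+,\cdot,x\mapsto\exp(qx))$ are model complete. Moreover, the theory of $\QQ_{p,\exp}$ is axiomatized by its existential sentences together with the recursive set $T_p$ of \S\ref{subsec:padic}.
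\end{thm}

We then let the prime vary. In this form Tarski's problem has an unconditional solution.

\begin{thm}[Decidability for almost all primes]\label{thm:almostall}
There is an algorithm which, given a sentence $\sigma$ in the language of valued fields with exponentiation, computes an integer $p_0$ and a sentence $\sigma'$ in the language of rings such that for all primes $p>p_0$,
\[
\QQ_{p,\exp}\models\sigma\iff\FF_p\models\sigma'.
\]
The set of sentences which hold in $\QQ_{p,\exp}$ for all but finitely many $p$ is decidable.
\end{thm}

There are similar statements for Laurent series and for the reals. For $\varepsilon>0$, let $\RR_\varepsilon$ be the ordered real field with a constant for $\varepsilon$ and the restriction of $\exp$ to $[-\varepsilon,\varepsilon]$.

\begin{thm}\label{thm:laurent}
\leavevmode
\begin{enumerate}
\item If $k$ is a field of characteristic zero with decidable theory, then the valued field $k((t))$ with $\exp:tk[[t]]\to1+tk[[t]]$ has decidable theory.
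\item The set of sentences which hold in $\RR_\varepsilon$ for all sufficiently small $\varepsilon$ is decidable.
\end{enumerate}
\end{thm}

Theorems \ref{thm:almostall} and \ref{thm:laurent} follow from a general principle. We call a valued field of equicharacteristic zero \emph{$E$-henselian} if it carries a homomorphism $E$ on its maximal ideal which has the Taylor expansion of $\exp$ and for which Newton's lemma holds (see \S\ref{subsec:ehens}).

\begin{thm}[Ax--Kochen--Ershov principle]\label{thm:ake}
Two $E$-henselian fields are elementarily equivalent if and only if they are elementarily equivalent as valued fields. An extension of $E$-henselian fields is elementary if and only if it is elementary as an extension of valued fields.
\end{thm}

Principles of this kind are known for fields with analytic structure \cite{vdD92,CL}, following \cite{DvdD}. There one assumes that a whole Weierstrass system acts on the field. The content of Theorem \ref{thm:ake} is that three recursive axiom schemes about a single function are enough.

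Our starting point is an idea of Eterovi\'c and Vermeulen \cite{EV}, who adapt a method of Bays, Kirby and Wilkie \cite{BKW}. They construct derivations on a valued field which respect its analytic functions and have prescribed constants. They then use Ax--Schanuel to show that a variety meets translates of the graph of such a function in the expected dimension. We construct derivations of this kind on Hahn fields, and deduce that the exponential equations satisfied in one Hahn field over a smaller one can always be presented as a non-singular system. Newton's lemma then turns an embedding which almost respects exponentiation into one which respects it exactly. This takes the place of Weierstrass preparation, which is the source of the extra functions in \cite{Mar1,Mar2}.

Several other ingredients have precedents. The differential forms we use are those of Ax \cite{Ax71}, which Kirby applied to exponential fields in \cite{Kir}. Embeddings of Hahn fields appear in the study of real exponentiation in \cite{DMM}, and axioms expressing Newton's lemma appear in \cite{MW}. Berarducci and Gallinaro \cite{BG} have recently used transversal intersections with the graph of $\exp$ to axiomatize the real exponential field under Schanuel's conjecture.

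We do not prove that $\QQ_{p,\exp}$ is decidable for a fixed $p$, or that $\RR_\varepsilon$ is decidable for a fixed $\varepsilon$. Those problems involve the transcendence of particular numbers. In the limit $p$ and $\varepsilon$ behave like variables, and this is why functional transcendence suffices.

\subsection{Structure of the paper}

\begin{enumerate}
\item[\S\ref{sec:prelims}:] We give the axioms, and recall what we need about henselian fields and Hahn fields.
\item[\S\ref{sec:derivations}:] We construct derivations on Hahn fields and deduce that Ax's forms are linearly independent.
\item[\S\ref{sec:embeddings}:] We prove the embedding theorem on which everything else rests.
\item[\S\ref{sec:mc}:] We prove Theorems \ref{thm:mc} and \ref{thm:ake} by a back-and-forth argument.
\item[\S\ref{sec:decidability}:] We deduce Theorems \ref{thm:almostall} and \ref{thm:laurent}.
\end{enumerate}

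\section{Preliminaries}\label{sec:prelims}

For a valued field $(K,v)$ we denote the valuation ring by $\cO_K$ and the maximal ideal by $\cM_K$. We write $\rv:K^\times\to\RV_K=K^\times/(1+\cM_K)$ for the quotient map. The valuation of a tuple is the minimum of the valuations of its entries. Let $\Lval$ be the language of valued fields and let $\cL=\Lval\cup\{E\}$. The function symbol $E$ is interpreted as $0$ outside its intended domain.

\subsection{\texorpdfstring{$E$}{E}-henselian fields}\label{subsec:ehens}

\begin{defn}
An \emph{$E$-henselian field} is a valued field $K$ of equicharacteristic zero with a map $E:\cM_K\to1+\cM_K$ satisfying the following.
\begin{enumerate}
\item[(E1)] $E(x+y)=E(x)E(y)$.
\item[(E2)] $v\bigl(E(x)-\sum_{i<N}x^i/i!\bigr)\geq Nv(x)$ for every $N\geq1$.
\item[(E3)] Let $f=(f_1,\ldots,f_m)$, where each $f_i$ is a polynomial over $\cO_K$ in $X_1,\ldots,X_m$, $E(X_1),\ldots,E(X_m)$. Let $J$ be the Jacobian determinant of $f$, computed formally by the rule $E'=E$. If $a\in\cM_K^m$ and $v(f(a))>2v(J(a))$, then there is $a'\in\cM_K^m$ with
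\[
f(a')=0\quad\text{and}\quad v(a'-a)\geq v(f(a))-v(J(a)).
\]
\end{enumerate}
\end{defn}

These conditions form a recursive set of $\cL$-sentences. Applying (E3) to ordinary polynomials in one variable shows that $K$ is henselian.

\subsection{\texorpdfstring{$p$}{p}-adic exponentiation}\label{subsec:padic}

In mixed characteristic we write $v_p$ for the valuation and $\cO_p$ for its ring. Let $T_p$ be the $\cL$-theory of $p$-adically closed fields with a homomorphism $E:q\cO_p\to1+q\cO_p$ such that:
\begin{enumerate}
\item $v_p\bigl(E(qx)-\sum_{i<N}(qx)^i/i!\bigr)\geq Nv_p(x)$ for all $x\in\cO_p$ and $N\geq1$;
\item if $f$ is an $m$-tuple of polynomials over $\cO_p$ in $X_1,\ldots,X_m,E(qX_1),\ldots,E(qX_m)$ with Jacobian determinant $J$, and $a\in\cO_p^m$ satisfies $v_p(f(a))>2v_p(J(a))$, then $f$ has a zero $a'$ with $v_p(a'-a)\geq v_p(f(a))-v_p(J(a))$.
\end{enumerate}
The coefficients of $\exp(qX)$ lie in $\ZZ_p$ and tend to zero. Hence $\QQ_{p,\exp}\models T_p$, by Hensel's lemma for restricted power series.

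Let $K\models T_p$, and let $v$ be the coarsening of $v_p$ with valuation ring $\cO_p[1/p]$. Its maximal ideal is $\cM_K=\bigcap_np^n\cO_p$. Its value group is the quotient of a $\ZZ$-group by $\ZZ$, so it is divisible.

\begin{lem}\label{lem:coarsen}
With the restriction of $E$ to $\cM_K$, the field $(K,v)$ is $E$-henselian.
\end{lem}

\begin{proof}
Since $v$ is trivial on $\QQ$, the residue characteristic is zero and (E1), (E2) hold. In (E3), substitute $qX$ for $X$ and multiply $f$ by a power of $p$ so that its coefficients lie in $\cO_p$. This changes neither $v(f(a))$ nor $v(J(a))$. The strict inequality for $v$ implies the one for $v_p$, and the conclusion for $v_p$ implies the one for $v$.
\end{proof}

\subsection{Henselian fields}\label{subsec:hens}

Put $\kappa=(2^{\aleph_0})^+$. We will treat two situations at the same time.

\begin{defn}
A \emph{rich field} is either
\begin{enumerate}
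\item[(a)] a $\kappa$-saturated $E$-henselian field, or
\item[(b)] a $\kappa$-saturated model of $T_p$, regarded as an $E$-henselian field by Lemma \ref{lem:coarsen}.
\end{enumerate}
\end{defn}

In case (b), valuation-theoretic terms refer to $v$, while formulas refer to the original structure with $v_p$. In both cases $\cM_K$ is an intersection of countably many definable sets. Rich fields have the following standard properties, for which \cite{vdD14} is a general reference.

\begin{enumerate}
\item[(V1)] \textbf{(Lifting)} The group $1+\cM_K$ is divisible. If $k\subseteq k'$ are subfields of the residue field, then every lift $k\to\cO_K$ extends to a lift of $k'$. The lifts of the elements of a transcendence basis of $k'/k$ may be chosen freely.

\item[(V2)] \textbf{(Immediate extensions \cite{Kap})} If $B'/B$ is an immediate extension of valued fields and $|B'|<\kappa$, then every valued field embedding $B\to K$ extends to $B'$. This holds because $K$ is henselian of equicharacteristic zero, and by saturation its pseudo-Cauchy sequences of length less than $\kappa$ have pseudo-limits.

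\item[(V3)] \textbf{(Elementary maps)} Let $K_1,K_2$ be rich fields of the same kind, let $B\subseteq B'$ be an immediate extension of subfields of $K_1$, and let $\eta:B'\to K_2$ be a valued field embedding. If $\eta|_B$ is a partial $\Lval$-elementary map from $K_1$ to $K_2$, then so is $\eta$. In case (a) this follows from quantifier elimination relative to $\RV$ \cite{Bas}, since $\RV_{B'}=\RV_B$. In case (b) it follows from Macintyre's quantifier elimination \cite{Mac}, since the elements of $1+\cM_{K_i}$ are $v_p$-units and $n$-th powers for every $n$.
\end{enumerate}

\subsection{Hahn fields}\label{subsec:hahn}

In case (b) the valuation $v$ need not have a cross-section, so we use Hahn fields with factor sets, as in \cite{Kap}.

\begin{defn}
A \emph{term group} is an abelian group $R$ with an exact sequence
\[
1\to k^\times\to R\xrightarrow{\ v\ }\Gamma\to0,
\]
where $k$ is a field of characteristic zero with $|k|\leq2^{\aleph_0}$, and $\Gamma$ is an ordered abelian group of finite rational rank.
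\end{defn}

For $\gamma\in\Gamma$, the set $v^{-1}(\gamma)\cup\{0\}$ is a one-dimensional vector space over $k$. Let $H(R)$ be the set of series $\sum_\gamma r_\gamma$ with $r_\gamma\in v^{-1}(\gamma)\cup\{0\}$ and well-ordered support. This is a spherically complete valued field with residue field $k$ and value group $\Gamma$. It contains $R$, and $\rv$ maps $R$ isomorphically onto $\RV_{H(R)}$. As $\Gamma$ is countable, $|H(R)|<\kappa$. The series $\exp(x)=\sum x^i/i!$ is summable for $x\in\cM_{H(R)}$, and $\exp$ satisfies (E1) and (E2).

\begin{defn}
A valued field embedding $\iota$ of $H(R)$ in an $E$-henselian field is \emph{exponential} if $\iota(\exp x)=E(\iota x)$ for all $x\in\cM_{H(R)}$.

Let $R\subseteq R'$ be an extension of term groups, inducing an extension of fields $k\subseteq k'$ and of ordered groups $\Gamma\subseteq\Gamma'$. We call it \emph{regular} if $k$ is relatively algebraically closed in $k'$ and $\Gamma$ is pure in $\Gamma'$, that is, $\Gamma'/\Gamma$ is torsion-free.
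\end{defn}

\section{Derivations on Hahn Fields}\label{sec:derivations}

In this section and the next, $R\subseteq R'$ is a regular extension of term groups, and
\[
L=H(R),\qquad L'=H(R'),\qquad F=L(R')\subseteq L'.
\]
Note that $L'/F$ is immediate. Fix a transcendence basis $(u_j)_j$ of $k'/k$, and elements $(r_l)_l$ of $R'$ whose values form a basis of $(\Gamma'/\Gamma)\otimes\QQ$. Let $\mathcal B$ be the set of all the $u_j$ and $r_l$. Then $F$ is algebraic over $L(\mathcal B)$.

The following is an explicit version of \cite[Theorem 1.1]{EV} for Hahn fields.

\begin{lem}\label{lem:derivations}
There are derivations $(\partial_\tau)_{\tau\in\mathcal B}$ on $L'$ such that:
\begin{enumerate}
\item $\partial_\tau(\exp x)=\exp(x)\,\partial_\tau x$ for all $x\in\cM_{L'}$;
\item $\partial_\tau\tau=\tau$, and $\partial_\tau\tau'=0$ for $\tau'\in\mathcal B\setminus\{\tau\}$;
\item the field of common constants of the $\partial_\tau$ is $L$.
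\end{enumerate}
\end{lem}

\begin{proof}
Fix $\tau$, and let $\delta$ be the derivation of $k'$ over $k$ whose values on the $u_j$ are prescribed by (2). Since $R\cap k'^\times=k^\times$ and the $r_l$ are multiplicatively independent modulo $Rk'^\times$, the rules
\[
\lambda|_R=0,\qquad\lambda(c)=\delta c/c\ \ (c\in k'^\times),\qquad
\lambda(r_l)=\begin{cases}1&\text{if }r_l=\tau,\\0&\text{otherwise}\end{cases}
\]
define a homomorphism from a subgroup of $R'$ to $(k',+)$. The target is divisible, so this extends to a homomorphism $\lambda_\tau$ on $R'$. Set
\[
\partial_\tau\Bigl(\sum r_\gamma\Bigr)=\sum\lambda_\tau(r_\gamma)\,r_\gamma,
\]
summing over the non-zero terms. For $r\in R'$ and $c\in k'$ we have $\partial_\tau(cr)=(\delta c+c\lambda_\tau(r))r$, so $\partial_\tau$ is additive. It does not enlarge supports, and it commutes with sums of summable families. The Leibniz rule holds on terms because $\lambda_\tau$ is a homomorphism, and therefore it holds on $L'$. Differentiating the exponential series gives (1), and (2) is immediate.

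Every $\partial_\tau$ vanishes on $L$. Conversely, if a series is a common constant, then so is each of its terms $r$. The number $\lambda_{r_l}(r)$ is the $l$-th coordinate of $v(r)$ in $(\Gamma'/\Gamma)\otimes\QQ$. Hence $v(r)\in\Gamma$ by purity, and $r=cr_0$ with $c\in k'$ and $r_0\in R$. Now $\partial_{u_j}c=0$ for all $j$, so $c$ is algebraic over $k$. Thus $c\in k$ and $r\in R$.
\end{proof}

For $x\in\cM_{L'}$ consider the K\"ahler differential
\[
\omega(x)=\frac{d\exp(x)}{\exp(x)}-dx.
\]
We will use the following result of Ax.

\begin{lem}[{\cite[Lemma 4]{Ax71}}]\label{lem:ax}
Let $C\subseteq C'$ be fields of characteristic zero, with $C$ relatively algebraically closed in $C'$. Let $e_1,\ldots,e_s\in C$ be $\QQ$-linearly independent, let $w_1,\ldots,w_s\in C'^\times$, and let $z\in C'$. If $\sum_je_j\,dw_j/w_j=dz$ in $\Omega_{C'/C}$, then every $w_j$ lies in $C$.
\end{lem}

\begin{prop}\label{prop:independent}
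If $x_1,\ldots,x_n\in\cM_{L'}$ are $\QQ$-linearly independent modulo $\cM_L$, then $\omega(x_1),\ldots,\omega(x_n)$ are $L'$-linearly independent in $\Omega_{L'/F}$.
\end{prop}

\begin{proof}
Suppose that $\sum c_i\omega(x_i)=0$ in $\Omega_{L'/F}$. Since $F$ is algebraic over $L(\mathcal B)$, in $\Omega_{L'/L}$ we have
\[
\sum_ic_i\omega(x_i)=\sum_{\tau\in\mathcal B}b_\tau\,d\tau
\]
for some $b_\tau\in L'$, almost all zero. Evaluating at $\partial_\tau$ gives $0=b_\tau\tau$, by Lemma \ref{lem:derivations}. So the relation already holds in $\Omega_{L'/L}$, and it suffices to prove independence there.

The rest is Ax's argument. Take a non-trivial relation in $\Omega_{L'/L}$ with as few non-zero $c_i$ as possible, one of them equal to $1$. Each $\partial_\tau$ acts on $\Omega_{L'/L}$ by the Lie derivative $a\,db\mapsto(\partial_\tau a)\,db+a\,d(\partial_\tau b)$. This action sends $\omega(x)$ to
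\[
d\Bigl(\frac{\partial_\tau\exp(x)}{\exp(x)}-\partial_\tau x\Bigr)=0.
\]
Hence $\sum(\partial_\tau c_i)\omega(x_i)=0$. By minimality all $\partial_\tau c_i$ vanish, so the $c_i$ lie in $L$.

Write $c_i=\sum_jm_{ij}e_j$, with $m_{ij}\in\ZZ$ and $\QQ$-linearly independent $e_j\in L$. Put $z_j=\sum_im_{ij}x_i$ and $w_j=\exp(z_j)$. Then $\sum_je_j\,dw_j/w_j=d(\sum_ic_ix_i)$. Being a field of constants, $L$ is relatively algebraically closed in $L'$, so Lemma \ref{lem:ax} gives $w_j\in L$. It follows that $\partial_\tau z_j=0$ for all $\tau$, and so $z_j\in\cM_L$ for all $j$. Some $m_{ij}$ is non-zero, which contradicts the assumption on the $x_i$.
\end{proof}

\section{Exponential Embeddings}\label{sec:embeddings}

Let $K$ be a rich field. The aim of this section is the following theorem.

\begin{thm}\label{thm:embedding}
Let $\varphi:F\to K$ be a valued field embedding whose restriction to $L$ is exponential. Then $\varphi$ extends to an exponential embedding $L'\to K$.
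\end{thm}

We use $\varphi$ to identify $\Gamma'$ with a subgroup of the value group of $K$, and we put
\[
I=\{z\in K: v(z)>\gamma\text{ for all }\gamma\in\Gamma'\}.
\]

\subsection{Correcting an approximate embedding}

\begin{lem}\label{lem:correction}
Assume that $\Gamma'\neq0$. Let $\psi:L'\to K$ be a valued field embedding extending $\varphi$ such that
\begin{equation}\label{eq:approx}
E(\psi x)-\psi(\exp x)\in I\quad\text{for all }x\in\cM_{L'}.
\end{equation}
Then $\varphi$ extends to an exponential embedding $L'\to K$.
\end{lem}

\begin{proof}
The set $\psi(L')+I$ is a local ring with maximal ideal $I$ and residue field $L'$. We look for a ring homomorphism $\psi':L'\to K$ extending $\varphi$ such that
\[
\psi'(a)-\psi(a)\in I\quad(a\in L'),\qquad\psi'(\exp x)=E(\psi'x)\quad(x\in\cM_{L'}).
\]
The first condition makes $\psi'$ a valued field embedding. It says that $(\psi'(a)-\psi(a))/\psi(b)\in\cM_K$ for all $b\in L'^\times$. So the requirements form a set of formulas in fewer than $\kappa$ unknowns $\psi'(a)$, with fewer than $\kappa$ parameters. By saturation it suffices to satisfy finitely many of them.

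Choose $x_1,\ldots,x_n\in\cM_{L'}$, $\QQ$-linearly independent modulo $\cM_L$, such that the finitely many arguments of $\exp$ under consideration lie in $\cM_L+\sum\ZZ x_i$. Put $y_i=\exp(x_i)$. Choose $a=(a_1,\ldots,a_m)\in\cM_{L'}^m$ with
\[
a_i=x_i,\qquad a_{n+i}=y_i-1\qquad(1\leq i\leq n)
\]
such that $F(a)$ contains all the elements under consideration. This is possible because $F$ has the non-trivial value group $\Gamma'$, so any generator can be scaled into $\cM_{L'}$.

Let $\mathfrak p\subseteq F[X_1,\ldots,X_m]$ be the ideal of $a$, and let $r$ be its height. The local ring $F[X]_{\mathfrak p}$ is regular, so its maximal ideal is generated by some $g_1,\ldots,g_r\in\mathfrak p$. We may take these to have coefficients in $\cO_F$. The space $\Omega_{F(a)/F}$ is the quotient of $\bigoplus_jF(a)\,dX_j$ by the gradients of the $g_i$ at $a$. It has dimension $m-r$, so these gradients are linearly independent. Now put
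\[
h_i=X_{n+i}+1-E(X_i)\qquad(1\leq i\leq n).
\]
Reading $E$ as $\exp$, the gradient of $h_i$ at $a$ is $dX_{n+i}-y_i\,dX_i$, whose image in $\Omega_{L'/F}$ is $y_i\omega(x_i)$. By Proposition \ref{prop:independent}, the gradients of $g_1,\ldots,g_r,h_1,\ldots,h_n$ at $a$ are therefore linearly independent. Complete them to a basis by $dX_j$, for $j$ in some set $S$.

Over $K$, consider the system $f$ of $m$ equations
\[
\varphi(g_1)=\cdots=\varphi(g_r)=0,\qquad h_1=\cdots=h_n=0,\qquad X_j-\psi(a_j)=0\quad(j\in S).
\]
By \eqref{eq:approx}, the entries of $f(\psi a)$ lie in $I$, and $J(\psi a)$ is congruent modulo $I$ to a non-zero element of $\psi(L')$. Thus $v(J(\psi a))\in\Gamma'$, and (E3) gives a zero $a'$ of $f$ with $a'\equiv\psi(a)$ modulo $I$.

For $P\in F[X]$ we have $\varphi(P)(a')\equiv\psi(P(a))$ modulo $I$. So $\varphi(P)(a')\neq0$ if $P\notin\mathfrak p$. If $P\in\mathfrak p$, then $QP\in(g_1,\ldots,g_r)$ for some $Q\notin\mathfrak p$, and so $\varphi(P)(a')=0$. Hence $a\mapsto a'$ defines an embedding $F(a)\to K$ which extends $\varphi$ and is congruent to $\psi$ modulo $I$. It respects $\exp$ at each $x_i$ because $h_i(a')=0$, and on $\cM_L$ by the hypothesis on $\varphi$. By (E1) it respects $\exp$ on $\cM_L+\sum\ZZ x_i$, as required.
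\end{proof}

\subsection{Induction on the rank}

When $\Gamma'$ is Archimedean, \eqref{eq:approx} follows from (E2) alone. In general we obtain it one convex subgroup at a time.

\begin{proof}[Proof of Theorem \ref{thm:embedding}]
We use induction on the number of convex subgroups of $\Gamma'$, which is finite. If $\Gamma'=0$ then $L'=F$ and there is nothing to prove. Otherwise let $\Delta$ be the largest proper convex subgroup of $\Gamma'$. Let $R_-\subseteq R$ and $R'_-\subseteq R'$ consist of the terms with value in $\Delta$, and put
\[
L_-=H(R_-),\qquad L'_-=H(R'_-),\qquad F_-=L_-(R'_-).
\]
The extension $R_-\subseteq R'_-$ is regular. By induction, $\varphi|_{F_-}$ extends to an exponential embedding $\varphi_-:L'_-\to K$.

We first show that $\varphi$ and $\varphi_-$ have a common extension to the compositum $FL'_-$. Let $w$ be the coarsening of $v$ on $L'$ with value group $\Gamma'/\Delta$. It is trivial on $L'_-$. An element of the ring $L[R']$ is a finite sum $\sum\ell_j\rho_j$ with $\ell_j\in L$ and $\rho_j\in R'$. Its part supported on any one coset of $\Delta$ therefore lies in $\rho\,L_-[R'_-]$ for some $\rho\in R'$. It follows that every $z\in F$ with $w(z)\geq0$ can be written as $z=c+\epsilon$, with $c\in F_-$ and $w(\epsilon)>0$.

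Take a non-zero element $\sum z_j\otimes e_j$ of $F\otimes_{F_-}L'_-$, with the $e_j$ linearly independent over $F_-$. Let $z$ be one of the $z_j$ of minimal $w$-value, and write $z_j/z=c_j+\epsilon_j$ as above. Then $e=\sum c_je_j$ is a non-zero element of $L'_-$. The images of our element in $L'$ and in $K$ are
\[
z\Bigl(e+\sum\epsilon_je_j\Bigr)\quad\text{and}\quad\varphi(z)\Bigl(\varphi_-(e)+\sum\varphi(\epsilon_j)\varphi_-(e_j)\Bigr).
\]
Since $v(e),v(e_j)\in\Delta$ and $v(\epsilon_j)>\Delta$, both images have valuation $v(z)+v(e)$. Hence $\varphi$ and $\varphi_-$ induce a valued field embedding $FL'_-\to K$. By (V2), this extends to a valued field embedding $\psi:L'\to K$.

It remains to check \eqref{eq:approx}. Write $x\in\cM_{L'}$ as $x_-+x_+$, where $x_-\in\cM_{L'_-}$ and $v(x_+)>\Delta$. We have $E(\psi x_-)=\psi(\exp x_-)$ because $\varphi_-$ is exponential. By (E2), applied in both $K$ and $L'$,
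\[
v\bigl(E(\psi x_+)-\psi(\exp x_+)\bigr)\geq Nv(x_+)\quad\text{for all }N.
\]
If $x_+\neq0$, the multiples of $v(x_+)$ are cofinal in $\Gamma'$ by the choice of $\Delta$. So this difference lies in $I$. Now (E1) gives \eqref{eq:approx}, and Lemma \ref{lem:correction} completes the proof.
\end{proof}

\section{Model Completeness}\label{sec:mc}

\subsection{Charts}

\begin{defn}
A subfield of a rich field $K$ is \emph{closed} if its residue field is relatively algebraically closed in that of $K$ and its value group is pure in that of $K$. A \emph{chart} of $K$ is an exponential embedding $\iota:H(R)\to K$ with closed image, where $R$ is a term group.
\end{defn}

\begin{lem}\label{lem:onemore}
Let $\iota:L=H(R)\to K$ be a chart and let $b\in K$. Then there are a regular extension $R\subseteq R'$ and a valued field embedding $\varphi:L(R')\to K$ extending $\iota$, whose image is closed and contains $b$.
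\end{lem}

\begin{proof}
We identify $R$ with a subgroup of $\RV_K$ by means of $\rv\circ\iota$, and we may assume that $b\notin\iota(L)$. Since $L$ is spherically complete, $v(b-\iota a)$ attains a maximum as $a$ ranges over $L$. After subtracting from $b$ such a best approximation, and dividing by an element of $\iota(R)$ if necessary, we are in one of two cases:
\begin{enumerate}
\item[(i)] $v(b)\notin\Gamma$, so that no non-zero multiple of $v(b)$ lies in $\Gamma$;
\item[(ii)] $v(b)=0$ and the residue of $b$ is not in $k$, so that it is transcendental over $k$.
\end{enumerate}

Let $\Gamma'$ be the pure hull of $\Gamma+\ZZ v(b)$ in the value group of $K$. Let $A\subseteq\RV_K$ be the group generated by $R$, $\rv(b)$ and one element of each value in $\Gamma'$. The elements of $A$ of value zero generate a subfield of the residue field of $K$. Let $k'$ be its relative algebraic closure there, and put $R'=Ak'^\times$. Then $R'$ is a term group with field $k'$ and value group $\Gamma'$, and $R\subseteq R'$ is regular.

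We construct a homomorphism $s:R'\to K^\times$ with $\rv\circ s=\mathrm{id}$ and $s(\rv b)=b$. By (V1), extend $\iota|_k$ to a lift of $k'$, sending the residue of $b$ to $b$ in case (ii). Together with $\iota|_R$, this defines $s$ on $Rk'^\times$. In case (i) we may further set $s(\rv b)=b$. The kernel $1+\cM_K$ of $\rv$ is divisible, so this partial section extends to $R'$.

Let $(e_\alpha)$ be a basis of $k'$ over $k$, and let $(\rho_\beta)$ be elements of $R'$ whose values represent the cosets of $\Gamma$ in $\Gamma'$. The products $e_\alpha\rho_\beta$ span $L[R']$ over $L$. For coefficients $\ell_{\alpha\beta}\in L$, almost all zero, both
\[
\sum\ell_{\alpha\beta}\,e_\alpha\rho_\beta\quad\text{and}\quad\sum\iota(\ell_{\alpha\beta})\,s(e_\alpha\rho_\beta)
\]
have valuation $\min\bigl(v(\ell_{\alpha\beta})+v(\rho_\beta)\bigr)$. Sending the first to the second is thus well defined and preserves valuations. It is a ring homomorphism, since $s$ is multiplicative, additive on $k'$, and equal to $\iota$ on $R$. Its extension to the field of fractions is the required $\varphi$.
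\end{proof}

\begin{defn}
Let $K_1,K_2$ be rich fields of the same kind. Charts $\iota_1$ of $K_1$ and $\iota_2$ of $K_2$ are \emph{matched} if they have the same domain and $\iota_2\circ\iota_1^{-1}$ is a partial $\Lval$-elementary map.
\end{defn}

\begin{prop}\label{prop:backforth}
Let $\iota_1,\iota_2$ be matched charts, let $i\in\{1,2\}$ and let $b\in K_i$. Then $\iota_1,\iota_2$ extend to matched charts $\iota_1',\iota_2'$ such that $b$ lies in the image of $\iota'_i$.
\end{prop}

\begin{proof}
By symmetry we may take $i=1$. Lemma \ref{lem:onemore} gives $R'$ and $\varphi_1:F=L(R')\to K_1$. By saturation, $\iota_2\circ\iota_1^{-1}$ extends to an $\Lval$-elementary map $\eta:\varphi_1(F)\to K_2$. Then $\varphi_2=\eta\circ\varphi_1$ is a valued field embedding extending $\iota_2$.

The image of $\varphi_2$ is closed. Indeed, $\varphi_1(k')$ is relatively algebraically closed in $K_1$, because its residue field is relatively algebraically closed in that of $K_1$. Since $\eta$ preserves the number of roots of each polynomial, $\varphi_2(k')$ is relatively algebraically closed in $K_2$. By Hensel's lemma, the same holds for the residue fields. In case (a), purity of the value group is preserved by the elementary map $\eta$. In case (b), $\Gamma'$ is pure in a divisible group, so it is divisible, and hence pure in the value group of $K_2$.

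By Theorem \ref{thm:embedding}, $\varphi_1$ and $\varphi_2$ extend to exponential embeddings $\iota_1'$ and $\iota_2'$ of $H(R')$. Since $H(R')/F$ is immediate, these are charts, and they are matched by (V3).
\end{proof}

Taking $K_1=K_2$ and $\iota_1=\iota_2$, we see in particular that every chart extends to one whose image contains a given finite tuple.

\subsection{Equicharacteristic zero}

\begin{proof}[Proof of Theorem \ref{thm:ake}]
In each statement one direction is trivial. Let $K_1,K_2$ be $\kappa$-saturated $E$-henselian fields. For matched charts, $\iota_2\circ\iota_1^{-1}$ is an isomorphism between $\cL$-substructures. By Proposition \ref{prop:backforth}, these isomorphisms have the back-and-forth property. So each of them is $\cL$-elementary.

Suppose that $K_1$ and $K_2$ are elementarily equivalent as valued fields. We may assume that they are $\kappa$-saturated. Let $k$ be the relative algebraic closure of $\QQ$ in $K_1$, which is trivially valued. By Hensel's lemma, the inclusion of $H(k^\times)=k$ is a chart of $K_1$. By saturation there is an $\Lval$-elementary map $k\to K_2$. Its image is the relative algebraic closure of $\QQ$ in $K_2$, so it is a chart too. Thus matched charts exist, and $K_1\equiv K_2$ in $\cL$.

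Now suppose that $K_1\subseteq K_2$ is elementary as an extension of valued fields. Passing to an elementary extension of the pair, we may assume that both fields are $\kappa$-saturated. Any finite tuple of $K_1$ lies in the image of a chart $\iota$ of $K_1$. Since $K_1$ is closed in $K_2$, the map $\iota$ is also a chart of $K_2$, and these two charts are matched. So the tuple has the same $\cL$-type in $K_1$ and in $K_2$.
\end{proof}

\subsection{A fixed prime}

Here $E$ is also defined at points outside $\cM_K$. These points are handled by the choice of the first chart.

\begin{proof}[Proof of Theorem \ref{thm:mc}]
Let $T$ consist of $T_p$ and the existential sentences true in $\QQ_{p,\exp}$. We show that $T$ is complete and model complete.

Let $K_1,K_2$ be $\kappa$-saturated models of $T$. By the existential axioms and saturation, there are $\cL$-embeddings $j_i:\QQ_{p,\exp}\to K_i$. Every element of $\cO_p$ is congruent modulo all powers of $p$ to an element of $j_i(\ZZ_p)$. Hence $j_i$ is a lift of the whole residue field of $v$, and so it is a chart with domain $H(\QQ_p^\times)=\QQ_p$. The charts $j_1,j_2$ are matched, because the theory of $p$-adically closed fields is model complete \cite{Mac}.

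Let $\iota_1,\iota_2$ be matched charts on $H(R)$ extending $j_1,j_2$. Suppose that $x\in H(R)$ and $\iota_i(x)\in q\cO_p$. Then $x=c+x'$ with $c\in q\ZZ_p$ and $x'\in\cM_{H(R)}$, and
\[
E(\iota_ix)=E(j_ic)\,E(\iota_ix')=\iota_i\bigl(\exp(c)\exp(x')\bigr),
\]
where $\exp(c)$ is the $p$-adic exponential of $c$. The argument of $\iota_i$ on the right does not depend on $i$. Therefore $\iota_2\circ\iota_1^{-1}$ is an isomorphism between $\cL$-substructures. By Proposition \ref{prop:backforth}, these isomorphisms have the back-and-forth property, so they are $\cL$-elementary. In particular, $T$ is complete.

Now let $K_1\subseteq K_2$ be an extension of models of $T$. As before, we may assume that both are $\kappa$-saturated. Choose $j_1$ and take $j_2=j_1$. Any finite tuple of $K_1$ lies in the image of a chart $\iota$ of $K_1$ extending $j_1$. The two fields have the same residue field and divisible value groups, so $\iota$ is also a chart of $K_2$. These two charts are matched, since $K_1\subseteq K_2$ is $\Lval$-elementary. So the tuple has the same $\cL$-type in both fields, and $T$ is model complete.

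Finally, an extension of models of the theory of $(\ZZ_p,+,\cdot,x\mapsto\exp(qx))$ induces an extension of their fraction fields, which are models of $T$. The valuation rings are compatible, because the maximal ideal of each is generated by $p$. The extension of fields is elementary, and hence so is the extension of rings.
\end{proof}

\section{Decidability}\label{sec:decidability}

\subsection{Almost all primes}

\begin{lem}\label{lem:examples}
If $p$ is odd, then $\QQ_{p,\exp}$ with the valuation $v_p$ satisfies \textup{(E1)}, \textup{(E3)}, and the instances of \textup{(E2)} with $N<p$. If $k$ has characteristic zero, then $(k((t)),\exp)$ is $E$-henselian.
\end{lem}

\begin{proof}
Axiom (E1) is clear, and so is (E2) for $k((t))$. Let $N<p$ and $i\geq N$. If $i<p$ then $v_p(i!)=0$, and if $i\geq p$ then $v_p(i!)\leq(i-1)/(p-1)\leq i-N$. Hence $v_p(x^i/i!)\geq Nv_p(x)$ for $x\in p\ZZ_p$, which gives (E2).

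In either field, (E1) and the case $N=2$ of (E2) show that for $f$ as in (E3), with Jacobian matrix $Df$, and for $a,h\in\cM^m$,
\[
v\bigl(f(a+h)-f(a)-Df(a)h\bigr)\geq2v(h),\qquad v\bigl(Df(a+h)-Df(a)\bigr)\geq v(h).
\]
Suppose that $v(f(a))>2v(J(a))$, and put $h=-Df(a)^{-1}f(a)$. Then
\[
v(h)\geq v(f(a))-v(J(a))>v(J(a))\geq0.
\]
So $a+h\in\cM^m$, $v(J(a+h))=v(J(a))$, and $v(f(a+h))>v(f(a))$ unless $f(a)=0$. The field is complete and discretely valued, so iterating this step converges to the zero required by (E3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:almostall}]
Let $T$ be the recursive set of axioms for $E$-henselian fields whose value group is a $\ZZ$-group. By Theorem \ref{thm:ake} and the classical Ax--Kochen--Ershov theorem \cite{vdD14}, two models of $T$ are elementarily equivalent as soon as their residue fields are. By compactness, every $\cL$-sentence $\sigma$ is equivalent modulo $T$ to a sentence $\sigma'$ about the residue field.

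We find $\sigma'$, together with a proof of the equivalence, by enumerating all proofs from $T$. The proof uses finitely many axioms. Take $p_0>2$ larger than every $N$ for which it uses (E2), and larger than every prime which it assumes to be invertible in the residue field. By Lemma \ref{lem:examples}, all the axioms used hold in $\QQ_{p,\exp}$ for $p>p_0$. This proves the first statement.

By a theorem of Ax \cite{Ax68}, it is decidable whether a sentence in the language of rings holds in $\FF_p$ for all but finitely many $p$. The second statement follows.
\end{proof}

\subsection{Laurent series and the real germ}

\begin{proof}[Proof of Theorem \ref{thm:laurent}]
Let $K$ be an $E$-henselian field whose theory as a valued field is decidable. By Theorem \ref{thm:ake}, adding (E1)--(E3) to that theory gives a recursive axiomatization of the complete $\cL$-theory of $K$. So this theory is decidable as well.

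If $k$ is decidable of characteristic zero, then the valued field $k((t))$ is decidable by the Ax--Kochen--Ershov theorem. With Lemma \ref{lem:examples}, this proves (1).

For (2), let $K$ be a non-principal ultrapower of $\RR$ over a countable set. Let $\cO_K$ be the ring of finite elements, and let $E$ be the restriction of the exponential to the infinitesimals. Axiom (E1) is clear, and (E2) follows from Taylor's formula. In the situation of (E3), there is a real number $C\geq1$ such that $Df$ is $C$-Lipschitz on the unit ball and $\|Df(a)^{-1}\|\leq C/|J(a)|$. The hypothesis says that $\|f(a)\|/|J(a)|^2$ is infinitesimal. The Newton--Kantorovich theorem, transferred to $K$, then gives a zero $a'$ with $\|a'-a\|\leq2C\|f(a)\|/|J(a)|$. So $K$ is $E$-henselian.

The residue field of $K$ is $\RR$, and its value group is divisible and non-trivial. Hence $K$ is decidable as a valued field, and therefore as an $\cL$-structure. By transfer and overspill, a sentence $\sigma$ holds in $\RR_\varepsilon$ for all sufficiently small $\varepsilon$ if and only if, for every positive $\varepsilon\in\cM_K$, it holds in $K$ with $E$ restricted to $[-\varepsilon,\varepsilon]$. This last condition is an $\cL$-sentence which can be computed from $\sigma$.
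\end{proof}

\begin{thebibliography}{DMM94}

\bibitem[Ax68]{Ax68} J.~Ax, \emph{The elementary theory of finite fields}, Ann. of Math. (2) \textbf{88} (1968), 239--271.

\bibitem[Ax71]{Ax71} J.~Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem[Bas91]{Bas} \c S.~A.~Basarab, \emph{Relative elimination of quantifiers for Henselian valued fields}, Ann. Pure Appl. Logic \textbf{53} (1991), 51--74.

\bibitem[BG26]{BG} A.~Berarducci and F.~Gallinaro, \emph{On the elementary theory of the real exponential field}, arXiv:2603.08365.

\bibitem[BKW10]{BKW} M.~Bays, J.~Kirby and A.~J.~Wilkie, \emph{A Schanuel property for exponentially transcendental powers}, Bull. Lond. Math. Soc. \textbf{42} (2010), 917--922.

\bibitem[CL11]{CL} R.~Cluckers and L.~Lipshitz, \emph{Fields with analytic structure}, J. Eur. Math. Soc. \textbf{13} (2011), 1147--1223.

\bibitem[DD88]{DvdD} J.~Denef and L.~van den Dries, \emph{$p$-adic and real subanalytic sets}, Ann. of Math. (2) \textbf{128} (1988), 79--138.

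\bibitem[DMM94]{DMM} L.~van den Dries, A.~Macintyre and D.~Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. (2) \textbf{140} (1994), 183--205.

\bibitem[Dri92]{vdD92} L.~van den Dries, \emph{Analytic Ax--Kochen--Ersov theorems}, Contemp. Math. \textbf{131}, Part 3 (1992), 379--398.

\bibitem[Dri14]{vdD14} L.~van den Dries, \emph{Lectures on the model theory of valued fields}, in: Model Theory in Algebra, Analysis and Arithmetic, Lecture Notes in Math. 2111, Springer, 2014, 55--157.

\bibitem[EV26]{EV} S.~Eterovi\'c and F.~Vermeulen, \emph{Hensel minimality, $p$-adic exponentiation and Tate uniformization}, arXiv:2602.16433.

\bibitem[Kap42]{Kap} I.~Kaplansky, \emph{Maximal fields with valuations}, Duke Math. J. \textbf{9} (1942), 303--321.

\bibitem[Kir10]{Kir} J.~Kirby, \emph{Exponential algebraicity in exponential fields}, Bull. Lond. Math. Soc. \textbf{42} (2010), 879--890.

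\bibitem[Mac76]{Mac} A.~Macintyre, \emph{On definable subsets of $p$-adic fields}, J. Symbolic Logic \textbf{41} (1976), 605--610.

\bibitem[Mar13]{Mar1} N.~Mariaule, \emph{On the decidability of the $p$-adic exponential ring}, PhD thesis, University of Manchester, 2013.

\bibitem[Mar14]{Mar2} N.~Mariaule, \emph{Effective model-completeness for $p$-adic analytic structures}, preprint, 2014.

\bibitem[MW96]{MW} A.~Macintyre and A.~J.~Wilkie, \emph{On the decidability of the real exponential field}, in: Kreiseliana, A~K~Peters, 1996, 441--467.

\bibitem[Wil96]{Wil} A.~J.~Wilkie, \emph{Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function}, J. Amer. Math. Soc. \textbf{9} (1996), 1051--1094.

\end{thebibliography}

\end{document}
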